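# Quadratic presentations of pro-algebraic fundamental groups in all characteristics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pridham proved that the pro-unipotent radical of the pro-algebraic fundamental group of a compact Kähler manifold is quadratically presented. We prove the same for the full $\ell$-adic pro-algebraic fundamental group of any normal proper variety over any algebraically closed field, for every odd prime $\ell$ different from the characteristic. In positive characteristic this was known only for the quotient seen by arithmetic local systems. The main step is a proof, for odd $\ell$, of the strong density conjecture of Esnault and Kerz. We also obtain formality and hard Lefschetz for all semisimple $\ell$-adic local systems.

## 1. Introduction

Let $\Gamma$ be the fundamental group of a space or variety $X$, and let $E$ be a field of characteristic zero. Let $\rho:\Gamma\to G(E)$ be a Zariski-dense homomorphism to a pro-reductive group. The *relative completion* $\mathcal G=\exp(\mathfrak u)\rtimes G$ is the universal pro-unipotent extension of $G$ to which $\rho$ lifts. If $G$ is the full reductive completion of $\Gamma$, then $\mathcal G$ is the pro-algebraic completion and $\exp(\mathfrak u)$ is its pro-unipotent radical.

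Put $H_i=H^i(X,\mathcal O(G))^\vee$, where $\mathcal O(G)$ is viewed as an ind-local system. We call $\mathfrak u$ *quadratic* if there is a $G$-equivariant isomorphism
$$\mathfrak u\;\cong\;\mathfrak q:=\widehat{\mathrm{Lie}}(H_1)\big/\big(\cup^\vee H_2\big).$$
Here $\widehat{\mathrm{Lie}}$ is the free pro-nilpotent Lie algebra, and $\cup^\vee:H_2\to\widehat\Lambda^2H_1$ is dual to the cup product.

### Previous results

*Over $\mathbb C$.* Pridham [P1, Cor. 6.3] proved that $\mathfrak u$ is quadratic when $X$ is a compact Kähler manifold. This extended [DGMS], [GM], [Si] and [Ha]; see also [KTP]. For normal projective varieties, the case $G=1$ is due to Arapura, Dimca and Hain [ADH]. Deng has extended the Goldman–Millson theorem to normal compact Kähler varieties (see [De]). Mixed twistor structures on deformation rings of local systems on arbitrary complex varieties are constructed in [BBT].

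*In characteristic $p$.* A local system on a variety over $\overline{\mathbb F}_p$ is *arithmetic* if its isomorphism class is fixed by a power of Frobenius. Pridham [P2] proved quadraticity for smooth proper $X/\overline{\mathbb F}_p$ when the representations of $G$ are arithmetic. A deformation space of positive dimension has uncountably many points, and only countably many of them are arithmetic. Neither Hodge theory nor weights apply directly to the others.

Esnault and Kerz [EK2] conjectured that arithmetic points are dense in every Frobenius-stable closed subset of a deformation space. They proved this in rank one for proper varieties and tori [EK1], and in tame rank two on $\mathbb P^1\setminus\{0,1,\infty\}$. They also proved density in the whole deformation space for curves, when $\ell>2$ and the residual representation is absolutely irreducible. Hard Lefschetz was known for arithmetic coefficients ([D1], [BBD], and recently [Zu]) and in rank one [EK1].

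### Results

Throughout, $\ell$ is an **odd** prime invertible in the ground field, and $L=\overline{\mathbb Q}_\ell$. Representations and cocycles of profinite groups are continuous. Reductive groups may be disconnected.

**Theorem A.** *The Lie algebra $\mathfrak u$ is quadratic, for every $\rho$, in each of the following cases.*

1. *$\Gamma$ is the étale fundamental group of a connected normal proper variety $X$ over an algebraically closed field of any characteristic, and $E$ is $L$ or a finite extension of $\mathbb Q_\ell$.*
2. *$\Gamma$ is the fundamental group of a connected normal compact complex space $X$ bimeromorphic to a Kähler manifold, and $E$ is any field of characteristic zero.*

Exactly as in [P1, Remarks 6.6], this gives the Goldman–Millson theorem in all characteristics. For every semisimple lisse sheaf $V$ on a normal proper variety, the hull of the deformation functor of $V$ is the formal quadratic cone $\{\omega\in H^1(X,\mathrm{End}\,V):[\omega,\omega]=0\}$.

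**Theorem B.** *Let $X_0$ be a normal, geometrically connected variety over $\mathbb F_q$, and let $X=X_0\otimes\overline{\mathbb F}_q$. Let $\mathcal S$ be the space of semisimple representations $\pi_1(X)\to \mathrm{GL}_r(L)$ with a given semisimple reduction $\bar\rho$. If a Zariski-closed subset $Z\subset\mathcal S$ is stable under a power of Frobenius, then its arithmetic points are Zariski dense in $Z$.*

For smooth $X_0$ this is the Strong Conjecture of [EK2], for odd $\ell$.

**Theorem C.** *Let $X$ be a connected smooth proper variety of dimension $d$ over an algebraically closed field, and let $V$ be any semisimple lisse $L$-sheaf on $X$.*

1. *The differential graded algebra $R\Gamma(X,\mathrm{End}\,V)$ is formal.*
2. *If $\eta$ is the class of an ample line bundle, then $\eta^i:H^{d-i}(X,V)\to H^{d+i}(X,V)(i)$ is an isomorphism for all $i\ge0$.*

To my knowledge, Theorem B is new, as are Theorems A(1) and C in positive characteristic. Theorem A(2) is close to the results over $\mathbb C$ quoted above. I include its short proof so that Theorem A contains Pridham's theorem.

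The assumption $\ell\neq2$ enters only through the result (F1) below. The strategy of reducing to arithmetic points is due to Drinfeld [Dr] and to Esnault and Kerz, who also observed that their conjecture implies hard Lefschetz. The main new ingredient is Proposition 3.1, which produces periodic points on arbitrarily singular deformation spaces.

## 2. Results used

**(F1) De Jong's conjecture** ([dJ, Conj. 2.3], proved for $\ell>2$ by Gaitsgory [Ga, §1.4]). Let $X_0/\mathbb F_q$ be normal and geometrically connected, and let $\mathbb F$ be a finite field of characteristic $\ell$. Under any representation $\pi_1(X_0)\to\mathrm{GL}_r(\mathbb F((t)))$, the geometric fundamental group $\pi_1(X)$ has finite image.

**(F2) Weights.** Let $X_0$ be as in (F1). Weights are taken with respect to a fixed isomorphism $L\cong\mathbb C$.

- (a) Every irreducible lisse Weil sheaf on $X_0$ is pure ([La, VII.6–7], [D2, §1]). A rank one Weil sheaf has finite geometric monodromy [D1, 1.3.4].
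- (b) Consequently, every lisse Weil sheaf has a finite increasing weight filtration $W$, indexed by real numbers. Its graded pieces are pure and geometrically semisimple [D1, 3.4.1].
- (c) Let $V$ be lisse and pure of weight $0$. Then $H^i(X,V)$ has weights $\le i$ if $X$ is proper, and weights $\ge i$ if $X$ is smooth [D1, 3.3.4–5]. If $X$ is smooth and projective, hard Lefschetz holds for $V$ [BBD, 5.4.10].

**(F3) Pseudorepresentations.** Let $\Gamma$ be a topologically finitely generated profinite group. Let $O\subset L$ be the ring of integers of a finite extension of $\mathbb Q_\ell$, with residue field $\mathbb F$. Let $\bar\rho:\Gamma\to\mathrm{GL}_r(\mathbb F)$ be semisimple. We use determinants in the sense of Chenevier [Ch].

- (a) The determinant of $\bar\rho$ has a universal deformation over a complete noetherian local $O$-algebra $R$ with residue field $\mathbb F$. The formation of $R$ commutes with enlarging $O$. The ring $R$ is topologically generated by the coefficients $\Lambda_j(g)$ of the characteristic polynomials of the elements $g\in\Gamma$. The set $\mathcal S$ of semisimple $L$-representations with reduction $\bar\rho$ is $\mathrm{Hom}_O(R,L)$. This is the maximal spectrum of the noetherian Jacobson ring $R\otimes_OL$, which defines the Zariski topology on $\mathcal S$. See [Ch] and [EK2, §§2–5].
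- (b) Over an algebraically closed field, every determinant on an algebra comes from a unique semisimple representation [Ch, Thm. A]. By Amitsur's formula, $\Lambda_j(\sum a_ig_i)$ is a universal polynomial in the $a_i$ and in the values of the $\Lambda_k$ on words in the $g_i$.
- (c) Let $\mathcal E$ be the quotient of $R[[\Gamma]]$ by the closed Cayley–Hamilton ideal. The universal determinant, and hence its trace $T=\Lambda_1$, factors through $\mathcal E$. The algebra $\mathcal E$ is a finite $R$-module, and $\Gamma\to\mathcal E$ is continuous for the adic topology [WE, Prop. 3.6].

**(F4) Relative completions** ([P1, §4], [P2, §2.1]). For a representation $W$ of $G$ we have $H^i(\mathcal G,W)=(H^i(\mathfrak u)\otimes W)^G$. The natural map $H^i(\mathcal G,W)\to H^i(X,W)$ respects cup products. It is bijective for $i=1$ and injective for $i=2$. In particular, $\mathfrak u^{\mathrm{ab}}=H_1$, and $\cup^\vee H_2$ is the kernel of the bracket $\widehat\Lambda^2H_1\to\mathrm{gr}_2\mathfrak u$. Here $\mathrm{gr}$ refers to the lower central series.

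Let $\mathfrak n$ be a finite-dimensional nilpotent Lie algebra with $G$-action. Lifts of $\rho$ to $\exp(\mathfrak n)\rtimes G$ are the same as cocycles $\Gamma\to\exp(\mathfrak n)$. By the conjugacy of Levi subgroups, each such lift is $\exp(\mathfrak n)$-conjugate to one induced by an equivariant homomorphism $\mathfrak u\to\mathfrak n$.

## 3. Periodic points of an automorphism of a local ring

Given an automorphism $\phi$ of a ring, write $I_N$ for the ideal generated by all elements $\phi^N(a)-a$. It defines the fixed scheme of $\phi^N$.

**Proposition 3.1.** *Let $(A,\mathfrak m)$ be a complete noetherian local $O$-algebra with residue field $\mathbb F$. Assume that $A$ is a domain containing $O$. Let $\phi$ be an $O$-algebra automorphism such that $A/I_N$ is finite over $O$ for all $N\geq1$.*

*Then a single nonzero $b\in A$ kills the $\ell$-power torsion of $A/I_N$ for every $N$. Consequently, if $f\in A$ lies in $I_NA[1/\ell]$ for all $N$, then $f=0$.*

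*Proof.* Let $\dim A=d+1$. Then $A$ is finite over a subring $A_0=O[[x_1,\dots,x_d]]$.

*Step 1. There is a nonzero $a\in A$ such that, for every system of parameters $z_1,\dots,z_{d+1}$ and every $h\in A$,*
$$z_{d+1}h\in(z_1,\dots,z_d)\ \Longrightarrow\ ah\in(z_1,\dots,z_d).\tag{3.1}$$

This is a standard result of Roberts and Schenzel (see [BH, §8.1]). Here is the proof. By local duality, $H^j_{\mathfrak m}(A)$ is the Matlis dual of $\mathrm{Ext}_{A_0}^{d+1-j}(A,A_0)$. For $j\le d$ this Ext module is finitely generated and torsion. So some nonzero $a_0\in A_0$ kills $H^j_{\mathfrak m}(A)$ for all $j\le d$.

The Koszul complex $K$ on $z_1,\dots,z_{d+1}$ has homology of finite length. Hence there is a spectral sequence $K_i\otimes H^j_{\mathfrak m}(A)\Rightarrow H_{i-j}(K)$. Only the terms with $0\le j\le d$ contribute to $H_1(K)$, so $a=a_0^{d+1}$ kills $H_1(K)$.

A relation $z_{d+1}h=\sum_{i\le d}c_iz_i$ gives a $1$-cycle with last coordinate $h$. The last coordinate of any boundary lies in $(z_1,\dots,z_d)$. This proves (3.1).

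*Step 2. A Jacobian relation.* Choose $x_{d+1},\dots,x_n\in\mathfrak m$ generating $A$ as an $A_0$-algebra. For $j>d$, let $g_j$ be the minimal polynomial of $x_j$ over $\mathrm{Frac}\,A_0$. Its coefficients lie in $A_0$. Since the characteristic is zero,
$$\delta:=\prod_{j>d}g_j'(x_j)\ne0 .$$

Now fix $N$, and put $I=I_N$ and $y_i=\phi^N(x_i)-x_i$. Since $\phi$ is continuous, $I=(y_1,\dots,y_n)$. View $g_j$ as a power series over $O$ in $d+1$ variables. It vanishes at $(x_1,\dots,x_d,x_j)$. Applying $\phi^N$ shows that it also vanishes at $(x_1+y_1,\dots,x_d+y_d,x_j+y_j)$. Taylor expansion gives $g_j'(x_j)y_j\in(y_1,\dots,y_d)+I^2$. Therefore
$$\delta I\subset(y_1,\dots,y_d)+I^2.\tag{3.2}$$

*Step 3. Passing to a system of parameters.* By hypothesis $(\ell)+I$ is $\mathfrak m$-primary. So no non-maximal prime containing $\ell$ contains $I^2$.

Recall the coset form of prime avoidance: if an ideal $\mathfrak a$ is contained in none of finitely many primes, then every coset of $\mathfrak a$ has an element outside all of them. Using it, choose successively $z_i\in y_i+I^2$, for $1\le i\le d$, with $\dim A/(\ell,z_1,\dots,z_i)=d-i$.

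Put $J=(z_1,\dots,z_d)\subset I$. By (3.2) we have $\delta\cdot(I/J)\subset I\cdot(I/J)$. The module $I/J$ has $n$ generators, so the determinant trick gives an element $\delta_N\in\delta^n+I$ with $\delta_NI\subset J$.

*Step 4. Conclusion.* Suppose $\ell^ef\in I$ with $e\geq1$. Then $\ell^e\delta_Nf\in J$. Apply (3.1) to the system of parameters $z_1,\dots,z_d,\ell^e$. It gives $a\delta_Nf\in J\subset I$, and hence $a\delta^nf\in I$. The element $b=a\delta^n$ is nonzero and independent of $N$. This proves the first assertion.

For each $j$, the automorphism $\phi$ has finite order on the finite ring $A/\mathfrak m^j$. So $I_N\subset\mathfrak m^j$ for some $N$, and therefore $\bigcap_NI_N=0$. If $f\in I_NA[1/\ell]$ for all $N$, then $bf\in\bigcap_N I_N=0$, so $f=0$. ∎

## 4. Proof of Theorem B

Let $Y\to X$ be a connected finite étale Galois cover of a connected variety over an algebraically closed field. Put
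$$\Gamma_Y=\pi_1(X)\big/\ker\big(\pi_1(Y)\to\pi_1(Y)^{(\ell)}\big),$$
where $(\ell)$ denotes the maximal pro-$\ell$ quotient. This group is topologically finitely generated, because $H^1(Y,\mathbb F_\ell)$ is finite.

An $L$-representation of $\pi_1(X)$ factors through $\Gamma_Y$ if and only if its semisimplified reduction is trivial on $\pi_1(Y)$. Indeed, both conditions say that the image of $\pi_1(Y)$ is pro-$\ell$. So every $L$-representation factors through some $\Gamma_Y$. It also follows that:

$(*)$ *If a homomorphism from $\pi_1(X)$ to a linear algebraic group over $L$ factors through $\Gamma_Y$, then so does every lift of it to a unipotent extension of that group.*

In the setting of Theorem B, choose $Y$ trivialising $\bar\rho$, and put $\Gamma=\Gamma_Y$. All points of $\mathcal S$ factor through $\Gamma$. The topology of [EK2] is defined by characteristic polynomials, so it agrees with the topology given by (F3) for $\Gamma$.

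We are free to enlarge $\mathbb F_q$. So we may assume that the base point is rational and that $\pi_1(X_0)=\pi_1(X)\rtimes\widehat{\mathbb Z}$. Let $\phi$ be conjugation by the geometric Frobenius $F$. We may also assume that $\phi$ preserves $\pi_1(Y)$ and $\bar\rho$. Then $\phi$ acts on $\Gamma$. It acts on $R$ by $\Lambda_j(g)\mapsto\Lambda_j(\phi g)$, and it acts semilinearly on $\mathcal E$. The arithmetic points of $\mathcal S$ are the periodic points of $\phi$.

The next two lemmas extend to arbitrary $\bar\rho$ facts that are familiar for absolutely irreducible $\bar\rho$ from [dJ] and [EK2]. A weight argument related to the second appears in [Li].

**Lemma 4.1.** *$R/I_N$ is finite over $O$ for every $N$.*

*Proof.* Suppose not. Then $R/(\ell,I_N)$ has positive dimension. Normalising a one-dimensional quotient domain gives a continuous map $\psi:R\to\mathbb F'[[t]]$, with $\mathbb F'$ finite. It has infinite image and satisfies $\psi\phi^N=\psi$.

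Put $K=\mathbb F'((t))$. By (F3b), $\psi$ corresponds to a semisimple representation $\tau=\bigoplus\tau_i^{\oplus m_i}$ of the abstract group $\Gamma$ over $\overline K$. Here the $\tau_i$ are irreducible and pairwise non-isomorphic.

We first show that each $\tau_i$ is continuous and defined over a finite extension of $K$. Let $c(g)$ be a matrix entry of $\tau_i(g)$. The map $\overline K[\Gamma]\to\prod_j\mathrm{End}_{\overline K}(\tau_j)$ is onto. Lifting suitable matrix units gives $u,v\in\overline K[\Gamma]$ such that $\tau(ugv)$ has characteristic polynomial
$$(x-c(g))^{m_i}x^{r-m_i}\qquad\text{for all }g\in\Gamma.$$
Write $m_i=\ell^sm'$ with $\ell\nmid m'$. The coefficient of $x^{r-\ell^s}$ is $-m'c(g)^{\ell^s}$. By Amitsur's formula, this is a continuous function of $g$ with values in a fixed finite extension $K_1$ of $K$. Hence $c$ is continuous with values in $K_1^{1/\ell^s}$, which is again finite over $K$. So $\tau_i$ is continuous over a local field $K'$.

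By the uniqueness in (F3b), $\phi^N$ permutes the classes of the $\tau_i$. Thus $\tau_i\circ\phi^M=Q\tau_iQ^{-1}$ for some $M\ge1$ and some matrix $Q$. The $O_{K'}$-span of the compact group $\tau_i(\Gamma)$ is a finite free $O_{K'}$-module. The group $\Gamma$ acts on it by left multiplication, and $F^M$ acts on it by conjugation by $Q$. The automorphism group of this module is profinite, so these actions extend to a continuous representation of $\pi_1(X_0\otimes\mathbb F_{q^M})$.

By (F1), $\tau_i(\Gamma)$ is finite. So all eigenvalues of all $\tau(g)$ are roots of unity, and all $\psi(\Lambda_j(g))$ lie in $\mathbb F'$. By (F3a), $\psi(R)\subset\mathbb F'$. This is a contradiction. ∎

**Lemma 4.2.** *$(R/I_N)[1/\ell]$ is reduced for every $N$.*

*Proof.* Replacing $q$ by $q^N$, we may take $N=1$. By Lemma 4.1, it suffices to show that every $O$-algebra map $\psi:R/I_1\to L[\epsilon]/(\epsilon^2)$ has image in $L$. Write $\psi\circ T=T_0+\epsilon T_1$. In characteristic zero, the $\Lambda_j(g)$ are polynomials in the traces of powers of $g$. So it suffices to show that $T_1=0$.

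Let $S$ be the $L$-span of $\Gamma$ in $\mathcal E\otimes_{R,\psi}L[\epsilon]/(\epsilon^2)$. By (F3c) it is a finite-dimensional $L$-algebra. Since $\psi\phi=\psi$, the map $\phi$ induces an algebra automorphism of $S$, and $T_1$ is a $\phi$-invariant linear form on $S$.

Let $\Gamma$ act on $S$ by left multiplication, and let $F$ act by $\phi$. This makes $S$ a lisse Weil sheaf on $X_0$. By (F2b) it has a weight filtration $W$, whose steps are left ideals.

The element $1$ is fixed by $F$, so it lies in $W_{\le0}$. Hence $S=W_{\le0}$. The quotient $S/W_{<0}$ is therefore pure, and so it is a semisimple left $S$-module. It follows that $\mathrm{rad}\,S\subset W_{<0}$. Thus $\phi-1$ is bijective on $\mathrm{rad}\,S$, and the invariant form $T_1$ vanishes on $\mathrm{rad}\,S$.

The trace of an idempotent under a determinant of dimension $r$ is a root of $x(x-1)\cdots(x-r)$. So $T_1$ vanishes on idempotents. Matrix algebras are spanned by idempotents, and idempotents lift modulo the radical. Hence $S$ is spanned by its idempotents and its radical, and $T_1=0$. ∎

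*Proof of Theorem B.* After replacing $\phi$ by a power, we may assume that $Z$ is irreducible and $\phi$-stable. Let $f\in R\otimes_OL$ vanish at the arithmetic points of $Z$. We must show that $f$ vanishes on $Z$.

After enlarging $O$ and scaling $f$, we may assume that $f\in R$ and that $Z=\mathrm{Hom}_O(A,L)$, where $A$ is a $\phi$-equivariant quotient domain of $R$ containing $O$. By Lemma 4.1, $A/I_NA$ is finite over $O$. By Lemma 4.2, $(A/I_NA)[1/\ell]$ is a finite product of fields. Its $L$-points are arithmetic points of $Z$, so $f$ is zero in this ring for every $N$. By Proposition 3.1, $f=0$ in $A$. ∎

**Corollary 4.3.** *Every nonempty $\phi$-stable constructible subset of $\mathcal S$ contains an arithmetic point.*

*Proof.* Such a set contains a dense open subset of its closure, and the closure is $\phi$-stable. ∎

To apply this we need to know that continuity of a representation is an algebraic condition over $\mathcal S$. This observation is due to Wang-Erickson [WE]. Fix topological generators $\gamma_1,\dots,\gamma_m$ of $\Gamma$.

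**Lemma 4.4.** *Let $P\subset\mathrm{GL}_r$ be an algebraic subgroup over $L$. Let $\mathcal X(P)\subset\mathcal S\times P(L)^m$ be the set of tuples $(\sigma^{ss},\sigma(\gamma_1),\dots,\sigma(\gamma_m))$, where $\sigma:\Gamma\to P(L)$ is a representation whose semisimplification $\sigma^{ss}$ lies in $\mathcal S$. Then $\mathcal X(P)$ is Zariski closed.*

*Proof.* The $R$-subalgebra of $\mathcal E$ generated by the $\gamma_i$ is dense. It is also closed, being a submodule of a finite $R$-module. So $\mathcal E=R\langle t_1,\dots,t_m\rangle/\mathfrak b$ for some ideal $\mathfrak b$. Consider the following polynomial conditions on $(z,g_1,\dots,g_m)$:

- every element of $\mathfrak b$ vanishes at $(z,g)$;
- $\mathrm{tr}\,w(g)=z(T(w(\gamma)))$ for every word $w$.

Points of $\mathcal X(P)$ satisfy them, by the Cayley–Hamilton theorem.

Conversely, a solution defines a $z$-semilinear ring homomorphism $\mathcal E\to M_r(L)$. It is continuous because $\mathcal E$ is finite over $R$. Its restriction $\sigma$ to $\Gamma$ has image in $P(L)$ and trace $z\circ T$, since both statements hold on a dense subset. Thus $\sigma^{ss}=z$. ∎

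## 5. A finite-dimensional criterion for quadraticity

In this section $\Gamma$ and $E$ are as in either case of Theorem A.

A *test algebra* is a finite-dimensional graded Lie algebra $\mathfrak n=\bigoplus_{j\ge1}\mathfrak n_j$ with a semisimple action of $\Gamma$ by graded automorphisms. A cocycle $c:\Gamma\to\mathfrak n_1$ is *bad* if it lifts to a cocycle with values in $\exp(\mathfrak n/\mathfrak n_{\ge3})$, but not to one with values in $\exp(\mathfrak n)$. This depends only on the cohomology class of $c$.

Part (a) of the next lemma is essentially [P1, Cor. 6.4]. Part (b) is its converse.

**Lemma 5.1.**

- (a) *If $\mathfrak u$ is quadratic, then no test algebra whose action comes from $G$ has a bad cocycle.*
- (b) *If no test algebra over $\overline E$ has a bad cocycle, then $\mathfrak u$ is quadratic for every $\rho$ over $E$.*

We use the following truncations. Let $\alpha=(\Sigma,n)$, where $\Sigma$ is a finite set of irreducible representations of $G$ and $n\ge1$. Let $\mathfrak u_\alpha$ be the largest $G$-equivariant quotient of $\mathfrak u$ that is nilpotent of class at most $n$ and has all its irreducible constituents in $\Sigma$.

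Each $\mathfrak u_\alpha$ is finite-dimensional, because the groups $H^1(X,W)$ are. Equivariant automorphisms and derivations descend to these quotients, and $\mathfrak u=\varprojlim\mathfrak u_\alpha$. Define $\mathfrak q_\alpha$ in the same way. It is graded and generated in degree $1$. By (F4) there are natural surjections
$$\mathfrak q_\alpha\twoheadrightarrow\mathrm{gr}\,\mathfrak u_\alpha.\tag{5.1}$$

*Proof of Lemma 5.1.* (a) By (F4), a cocycle with values in $\exp(\mathfrak n/\mathfrak n_{\geq3})$ comes, up to conjugacy, from an equivariant homomorphism $\mathfrak q\to\mathfrak n/\mathfrak n_{\ge3}$. Its component $H_1\to\mathfrak n_1$ kills the quadratic relations, as one sees by evaluating them in $\mathfrak n_2$. So this component extends to a graded homomorphism $\mathfrak q\to\mathfrak n$, which gives the required lift.

(b) Since $G$ is reductive, $\mathfrak u\to H_1$ has an equivariant linear section. Such a section identifies $\mathfrak u/[\mathfrak u,[\mathfrak u,\mathfrak u]]$ with $\mathfrak q/\mathfrak q_{\ge3}$.

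Take $\mathfrak n=\mathfrak q_\alpha$. By the previous paragraph, the cocycle given by the projection $H_1\to\mathfrak n_1$ lifts to $\exp(\mathfrak n/\mathfrak n_{\geq3})$. By hypothesis it lifts to $\exp(\mathfrak n\otimes\overline E)$. The lift takes values in $\exp(\mathfrak n\otimes E')$ for some finite extension $E'/E$.

Regard $\mathfrak n\otimes E'$ as a Lie algebra over $E$. By (F4) we obtain an equivariant homomorphism $\mathfrak u\to\mathfrak n\otimes E'$ whose degree one component is the projection. It factors through $\mathfrak u_\alpha$ and so induces
$$\mathfrak u_\alpha\otimes E'\to\mathfrak q_\alpha\otimes E'.\tag{5.2}$$
This map is surjective, because $\mathfrak n_1$ generates $\mathfrak n$. Comparing dimensions shows that (5.1) and (5.2) are both isomorphisms.

It remains to make these isomorphisms compatible and defined over $E$. Let $D_\alpha$ be the affine space of $G$-equivariant derivations of $\mathfrak u_\alpha$ that induce the identity on $\mathfrak u_\alpha^{\mathrm{ab}}$. By (5.2) it has a point over $E'$. It is defined by inhomogeneous linear equations over $E$, so it has a point over $E$.

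A cofiltered limit of nonempty finite-dimensional affine spaces along affine maps is nonempty, by linear compactness. So we can choose a compatible family of such derivations. Each acts on $\mathrm{gr}_j\mathfrak u_\alpha$ as multiplication by $j$. Their eigenspaces therefore give compatible equivariant Lie algebra isomorphisms $\mathfrak u_\alpha\cong\mathrm{gr}\,\mathfrak u_\alpha\cong\mathfrak q_\alpha$. Passing to the limit gives $\mathfrak u\cong\mathfrak q$. ∎

## 6. Proof of Theorem A(1)

By Lemma 5.1(b), it suffices to exclude bad cocycles over $L$.

### 6.1 Arithmetic representations

This step is the weight argument of [P2], combined with the use of normality made in [ADH].

**Proposition 6.1.** *Let $X/\overline{\mathbb F}_q$ be connected, normal and proper. Let $\rho:\pi_1(X)\to\mathrm{GL}_r(L)$ be semisimple and arithmetic, and let $G$ be the Zariski closure of its image. After enlarging $\mathbb F_q$, the representation $\rho$ extends to a $G$-valued representation of the Weil group for which all representations of $G$ are pure of weight $0$. Moreover, $\mathfrak u$ is quadratic.*

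*Proof.* We may assume that $\rho\circ\phi=Q\rho Q^{-1}$. Then $Q$ lies in the normaliser $N$ of $G$ in $\mathrm{GL}_r$. Let $C$ be the centraliser of $G$.

The image of $\mathrm{Lie}\,N$ in $\mathfrak{gl}_r/\mathrm{Lie}\,G$ consists of $G$-invariant vectors. As $G$ is reductive, this gives $\mathrm{Lie}\,N=\mathrm{Lie}\,G+\mathrm{Lie}\,C$. So $GC$ has finite index in $N$. After replacing $\phi$ by a power we may therefore take $Q\in G(L)$. Extend $\rho$ to the Weil group by $F\mapsto Q$.

Let $W$ be an irreducible representation of $G$. By (F2a), $W$ is pure, and $\det W$ has finite order on $\pi_1(X)$, hence on $G$. So $W$ has weight $0$.

By (F2c), $H^1(X,W)$ has weights $\le1$ and $H^2(X,W)$ has weights $\le2$. Let $U\subset X$ be a smooth dense open subset. Since $X$ is normal, $\pi_1(U)\to\pi_1(X)$ is onto, so $H^1(X,W)$ injects into $H^1(U,W)$. Hence $H^1(X,W)$ is pure of weight $1$.

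By functoriality, $\phi$ acts on $\mathcal G$, and it induces conjugation by $Q$ on $G$. By the conjugacy of Levi subgroups, we can compose $\phi$ with an inner automorphism to obtain an automorphism $\theta$ of $\mathcal G$ that is the identity on the Levi subgroup $G$. Then $\theta$ acts $G$-equivariantly on $\mathfrak u$.

Inner automorphisms act trivially on cohomology. So under the maps of (F4), the action of $\theta\otimes1$ on $(H^i(\mathfrak u)\otimes W)^G$ corresponds to Frobenius on $H^i(X,W)$. Thus $\theta$ has weight $1$ on $H^1(\mathfrak u)$ and weights $\le2$ on $H^2(\mathfrak u)$.

It follows that $\theta$ has weight $-j$ on $\mathrm{gr}_j\mathfrak u_\alpha$. The weight decompositions of the $\mathfrak u_\alpha$ therefore give a $G$-equivariant grading $\mathfrak u=\prod_{j\ge1}\mathfrak u_j$, generated by $\mathfrak u_1\cong H_1$.

Write $\mathfrak u=\mathfrak f/\mathfrak r$, where $\mathfrak f=\widehat{\mathrm{Lie}}(\mathfrak u_1)$ and $\mathfrak r$ is a graded ideal in degrees $\ge2$. By Hopf's formula, $\mathfrak r/[\mathfrak f,\mathfrak r]$ is dual to $H^2(\mathfrak u)$. So it is concentrated in degrees $\le2$. Hence $\mathfrak r$ is generated in degree $2$, and $\mathfrak u\cong\mathfrak q$ by (F4). ∎

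### 6.2 Arbitrary representations over $\overline{\mathbb F}_q$

Let $X/\overline{\mathbb F}_q$ be connected, normal and proper. Suppose that some test algebra $\mathfrak n$ has a bad cocycle $c$. Let $\rho$ be the action on $\mathfrak n$, and let $G$ be the Zariski closure of its image. Put
$$P=\exp(\mathfrak n)\rtimes G,\qquad P_2=\exp(\mathfrak n/\mathfrak n_{\ge3})\rtimes G,\qquad P_1=\mathfrak n_1\rtimes G .$$

Choose faithful representations $W$ of $P$ and $W_2$ of $P_2$. Put $V=W|_G\oplus W_2|_G$ and $r=\dim V$. Embed $P$ in $\mathrm{GL}_r$ by $W\oplus(W_2|_G)$, and embed $P_2$ by $(W|_G)\oplus W_2$. In each case the summand in parentheses is acted on through the quotient $G$.

With these embeddings, suppose a homomorphism to $P$ or to $P_2$ has $G$-component $\rho'$. Then it has the same semisimplification as $\rho'$ acting on $V$.

Let $\bar\rho$ be the semisimplified reduction of $\rho$ acting on $V$, and take $\Gamma=\Gamma_Y$, $\phi$ and $\mathcal S$ as in §4. By $(*)$, all cocycles considered below factor through $\Gamma$. Let $\mathcal B\subset\mathcal S\times P_1(L)^m$ be the set of points satisfying these three conditions:

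- the point lies in the image of $\mathcal X(P_2)$;
- it does not lie in the image of $\mathcal X(P)$;
- its image in $G(L)^m$ generates a group acting semisimply on $V$.

The first two conditions are constructible, by Lemma 4.4 and Chevalley's theorem. The third is a constructible condition on tuples of matrices. So $\mathcal B$ is constructible, and so is its image $\mathcal B'\subset\mathcal S$.

By construction, $z\in\mathcal B'$ if and only if there is a representation $\rho':\Gamma\to G(L)$ such that:

- $\rho'$ is semisimple on $V$, with class $z$;
- $\mathfrak n$, with the action $\rho'$, has a bad cocycle $c'$.

The set $\mathcal B'$ is nonempty, because of $(\rho,c)$. It is $\phi$-stable, because we can replace $(\rho',c')$ by $(\rho'\circ\phi^{\pm1},c'\circ\phi^{\pm1})$.

By Corollary 4.3 there is such a pair $(\rho',c')$ with $\rho'$ arithmetic on $V$. Since $V$ is faithful, the Zariski closure $G'\subset G$ of the image of $\rho'$ is the group considered in Proposition 6.1. It acts on $\mathfrak n$ by graded automorphisms. Proposition 6.1 and Lemma 5.1(a), applied to $G'$, show that $c'$ is not bad. This contradiction proves Theorem A(1) over $\overline{\mathbb F}_q$.

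### 6.3 Arbitrary ground fields

**Lemma 6.2.** *Let $X$ be connected, normal and proper over an algebraically closed field $k$. Let $Y\to X$ be a connected finite étale Galois cover. Then there is a cover $Y'\to X'$ of the same kind over some $\overline{\mathbb F}_q$, with $\ell\nmid q$, and an isomorphism $\Gamma_Y\cong\Gamma_{Y'}$.*

*For $L$-representations $V$ of this group there are natural multiplicative quasi-isomorphisms $R\Gamma(X,V)\simeq R\Gamma(X',V)$. If $X$ is smooth, then $X'$ can be taken smooth. A given ample class on $X$ can be made to correspond to an ample class on $X'$.*

*Proof.* Spread out to a Galois cover $\mathscr Y\to\mathscr X$ of proper schemes over a finitely generated subring $B\subset k$ containing $1/\ell$. After localising $B$, we may assume the following:

- the geometric fibres of $\mathscr X$ and $\mathscr Y$ are connected and normal, and smooth if $X$ is;
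- the given ample bundle, if any, extends to a relatively ample one;
- the higher direct images of $\mathbb F_\ell$ under $\mathscr Y\to\mathrm{Spec}\,B$ are locally constant.

Let $B^{sh}$ be a strict henselisation of $B$ at a closed point, and let $Y'\to X'$ be the closed fibre over it. Extend $B\to k$ to $B^{sh}\to k$. By proper base change, the maps
$$Y\to\mathscr Y_{B^{sh}}\leftarrow Y'$$
induce isomorphisms on $H^*(-,\mathbb F_\ell)$.

For a connected noetherian scheme $Z$, the map $H^i(\pi_1(Z)^{(\ell)},\mathbb F_\ell)\to H^i(Z,\mathbb F_\ell)$ is bijective for $i=1$ and injective for $i=2$. So the two induced homomorphisms of pro-$\ell$ fundamental groups are bijective on $H^1$ and injective on $H^2$. By the pro-$\ell$ form of Stallings' theorem, they are isomorphisms. The three covers have the same Galois group, so $\Gamma_Y\cong\Gamma_{Y'}$.

A finite $\ell$-primary $\Gamma_Y$-module becomes, on the cover, an iterated extension of copies of $\mathbb F_\ell$. By dévissage and the Hochschild–Serre spectral sequence, restriction from $\mathscr X_{B^{sh}}$ to $X$ and to $X'$ is an isomorphism on cohomology with such coefficients. Passing to the limit and inverting $\ell$ gives the quasi-isomorphisms. ∎

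A bad cocycle for $\pi_1(X)$ factors, together with its action, through some $\Gamma_Y$. By $(*)$, badness can be tested on $\Gamma_Y\cong\Gamma_{Y'}$. So it gives a bad cocycle for $\pi_1(X')$, contradicting §6.2. This proves Theorem A(1). ∎

## 7. Proof of Theorem C

By Lemma 6.2 we may assume that the ground field is $\overline{\mathbb F}_q$. Let $\mathcal S$ be the space of §4 that contains $V$. Write $V_z$ for the sheaf corresponding to $z\in\mathcal S$.

**Finite approximations to formality.** By Kadeishvili's construction, a dg algebra with free cohomology $H$ over a commutative ring has a minimal $A_\infty$-model $(H,m_2,m_3,\dots)$. Over a field, the dg algebra is formal if and only if there is an $A_\infty$-morphism
$$(\mathrm{id},f_2,f_3,\dots):(H,m_2,m_3,\dots)\to(H,m_2,0,\dots).$$

When $H$ is finite-dimensional, this is a countable system of polynomial equations in the matrix entries of the $f_i$. Call the dg algebra *$n$-formal* if the finitely many equations of arity at most $n$ have a solution. This property depends only on the quasi-isomorphism class.

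Over $L$, a dg algebra that is $n$-formal for all $n$ is formal. Indeed, the equations then define a nonzero $L$-algebra of countable dimension. Such an algebra has an $L$-point, because $L$ is uncountable and algebraically closed.

Let $\mathcal B_n\subset\mathcal S$ be the set of $z$ for which $R\Gamma(X,\mathrm{End}\,V_z)$ is not $n$-formal. Let $\mathcal B_\eta$ be the set of $z$ for which hard Lefschetz fails. We may assume that the ample bundle is defined over $\mathbb F_q$. These sets are $\phi$-stable, because $\phi$ is induced by an automorphism of the scheme $X$. By Corollary 4.3, it suffices to show that they are constructible and contain no arithmetic point.

**Constructibility.** By noetherian induction, it suffices to show that each property is constant on a dense open subset of any irreducible closed $Z\subset\mathcal S$. After enlarging $O$, write $Z=\mathrm{Hom}_O(A,L)$, where $A$ is a quotient domain of $R$.

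By (F3b) and (F3c), the determinant at the generic point of $A$ comes from an absolutely semisimple representation $\mathcal E\to M_r(K')$, with $K'$ finite over $\mathrm{Frac}\,A$. Let $A'$ be the integral closure of $A$ in $K'$. It is a complete local domain, finite over $A$. The module $M=\mathcal E\cdot A'^r\subset K'^r$ is finite over $A'$ and carries a continuous action of $\Gamma$.

The complexes $R\Gamma(X,M)$ and $R\Gamma(X,\mathrm{End}\,M)$ have bounded, finitely generated cohomology over $A'$. Their formation commutes with derived tensor product by finite $A'$-modules. Choose a nonzero $f\in\ell A$ such that, over $A'[1/f]$:

- $M$ and all these cohomology modules are free;
- all geometric fibres of $M$ are semisimple.

Let $z'$ be an $L$-point of $A'[1/f]$ above $z\in Z$. The fibre of $M$ at $z'$ is $V_z$, and cohomology commutes with specialisation to $z'$. So a minimal model of $R\Gamma(X,\mathrm{End}\,M)[1/f]$ specialises to a minimal model of $R\Gamma(X,\mathrm{End}\,V_z)$.

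Thus $n$-formality at $z$ is the solvability at $z'$ of a finite polynomial system over $A'[1/f]$. Hard Lefschetz at $z$ is the invertibility at $z'$ of finitely many matrices over that ring. Both conditions are constructible, so both are constant on a dense open subset of $\mathrm{Spec}\,A'$. Since $A'$ is finite over $A$, they are constant on a dense open subset of $Z$.

**Arithmetic points.** Let $z$ be arithmetic. By Proposition 6.1, $V_z$ underlies a Weil sheaf that is pure of weight $0$. By (F2c), hard Lefschetz holds for $V_z$, and $H^i=H^i(X,\mathrm{End}\,V_z)$ is pure of weight $i$. Formality follows from the standard argument of Deligne and Sullivan (compare [D1, §5.3]), which we recall.

The graded automorphisms of the reduced tensor coalgebra on $H[1]$ form a pro-algebraic group. It is a split extension of $\prod_i\mathrm{GL}(H^i)$ by a pro-unipotent group. Frobenius gives an element of this group that preserves the minimal $A_\infty$-structure. By purity, the Zariski closure of the group generated by this element contains a cocharacter whose linear part is $t^i$ on $H^i$.

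By the conjugacy of Levi subgroups, we may replace the minimal model by an isomorphic one on which this cocharacter acts linearly. Each $m_n$ then commutes with it, and so has degree $0$. But $m_n$ has degree $2-n$. Hence $m_n=0$ for $n\ne2$.

So the sets $\mathcal B_n$ and $\mathcal B_\eta$ are all empty. ∎

## 8. Proof of Theorem A(2)

The group $\Gamma$ is finitely presented. So liftability of a cocycle is the solvability of a finite polynomial system. By the Lefschetz principle and Lemma 5.1(b), it suffices to exclude bad cocycles over $\mathbb C$.

Choose a proper modification $\pi:\widetilde X\to X$ with $\widetilde X$ a compact Kähler manifold. Since $X$ is normal, the fibres of $\pi$ are connected and $\pi_1(\widetilde X)\to\Gamma$ is onto. So a test algebra $\mathfrak n$ pulls back to a semisimple local system on $\widetilde X$.

We use the operator $d^c$ on forms with values in a semisimple local system, defined by a harmonic metric ([Si, §§1–2]; see [P1, Thm. 6.1]). It is compatible with morphisms, with tensor products, and with holomorphic pullback between compact Kähler manifolds. Every cohomology class has a $d^c$-closed representative, and
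$$\ker d\cap\ker d^c\cap(\mathrm{im}\,d+\mathrm{im}\,d^c)=\mathrm{im}\,dd^c.\tag{8.1}$$
In degree $1$ the right-hand side is zero.

**A flat connection on $\widetilde X$.** Let $c:\Gamma\to\mathfrak n_1$ be a cocycle that lifts to $\exp(\mathfrak n/\mathfrak n_{\ge3})$. Represent its class on $\widetilde X$ by a form $\omega_1\in\ker d\cap\ker d^c$. The existence of the lift implies that $[\omega_1,\omega_1]$ is $d$-exact.

Following [DGMS] and [GM], we construct $d^c$-exact $\mathfrak n_j$-valued $1$-forms $\omega_j$, for $j\ge2$, such that
$$d\omega_j=-\tfrac12\sum_{a+b=j}[\omega_a,\omega_b].\tag{8.2}$$
Given the earlier forms, the right-hand side is $d^c$-closed, and it is $d$-closed by the Jacobi identity. It is $d$-exact for $j=2$ and $d^c$-exact for $j\ge3$. By (8.1) it is $dd^c$-exact, so $\omega_j$ exists.

Put $\omega=\sum_j\omega_j$. Let $G$ be the Zariski closure of $\Gamma$ in $\mathrm{Aut}(\mathfrak n)$, and let $W$ be a faithful representation of $P=\exp(\mathfrak n)\rtimes G$. Through $G$, it defines a flat bundle $(\mathcal W,d)$ pulled back from $X$. By (8.2), the connection $\nabla=d+\omega$ on $\mathcal W$ is also flat. Its monodromy gives a cocycle $\pi_1(\widetilde X)\to\exp(\mathfrak n)$. After changing the sign of $\omega_1$ if necessary, the degree one part of this cocycle is cohomologous to $c$.

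**Descent to $X$.** Let $g:M\to\widetilde X$ be a resolution of an irreducible component of a fibre $\pi^{-1}(x)$, with $M$ a compact Kähler manifold. The class of $\omega_1$ comes from $X$, so $g^*\omega_1$ is $d$-exact. It is also $d^c$-closed, so it is zero by (8.1). Inductively, $g^*\omega_j$ is $d$-closed by (8.2), and it is $d^c$-exact, so it is zero too.

Thus $\omega$ restricts to zero on the smooth locus of the reduced fibre. In a $d$-flat local frame, a $\nabla$-flat section is therefore locally constant on that smooth locus. By continuity it is locally constant on the whole fibre. So $\nabla$ and $d$ define the same local system on $\pi^{-1}(x)$, and this local system is trivial.

Since $\pi$ is proper with connected fibres, a local system that is trivial on every fibre is pulled back from $X$. Hence the monodromy of $\nabla$ factors through $\Gamma$, and $c$ is not bad. ∎
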